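\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Oo}{\mathcal O}\newcommand{\Ku}{\mathcal K}
\newcommand{\No}{\mathcal N}\newcommand{\Di}{\mathcal D}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\Gr}{Gr}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}
\title[Mirror symmetry via wild nearby cycles]{Mirror symmetry for multiplicative quiver varieties via wild nearby cycles}
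\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a topological mirror symmetry theorem of Hausel--Thaddeus type for generic multiplicative quiver varieties of arbitrary quivers. It exchanges finite abelian covers with finite abelian quotients, and it holds in each cohomological degree and each weight. For the varieties with complete flags it holds with integral coefficients, away from the order of the groups. No Hitchin fibration is used. We reduce modulo a prime dividing the degree of the cover, and find that the wild nearby cycles of the cover are the twisted sectors of the quotient.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The mirror partners of Hausel--Thaddeus \cite{HT} come from a single symplectic variety, the moduli space for $\GL_n$, by two dual operations. Up to the contribution of the centre, the $\SL_n$-space is an abelian cover of it and the $\PGL_n$-space is a quotient by the dual group. Topological mirror symmetry, proved by Groechenig--Wyss--Ziegler \cite{GWZ}, therefore matches the cohomology of a rank one local system with that of a fixed locus. The proof rests on the duality of the proper fibres of the Hitchin map. Hausel \cite{Ha} conjectured a similar symmetry for character varieties, which are affine and have no algebraic fibration of this kind.

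This article gives a different explanation for such identities. It is local, and it applies to symplectic varieties with a multiplicative moment map. We use it to prove mirror symmetry for the multiplicative quiver varieties of Crawley-Boevey--Shaw \cite{CBS}.

Let $Q=(Q_0,Q_1)$ be a finite quiver, with loops allowed, and let $d$ be a dimension vector. Put $V_i=\C^{d_i}$ and $G=\prod_i\GL(V_i)$. Let $T$, $B$ and $U$ be the groups of diagonal, upper triangular and unipotent upper triangular elements of $G$. We write $R$ for the variety of tuples
\[
a_e\colon V_{t(e)}\to V_{h(e)},\qquad b_e\colon V_{h(e)}\to V_{t(e)}\qquad (e\in Q_1)
\]
for which all $\delta_e=\det(1+a_eb_e)$ are invertible. We may also require $a_e$ to be invertible for $e$ in a chosen subset of $Q_1$. Each arrow has two half-arrows $e^\pm$, to which we attach
\[
g_{e^+}=1+a_eb_e\in\GL(V_{h(e)}),\qquad g_{e^-}=(1+b_ea_e)^{-1}\in\GL(V_{t(e)}).
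\]
Fix a total order on the half-arrows, and let $\Phi\colon R\to G$ be the ordered product of these elements.

We call $q\in T$ \emph{generic} if the product of its diagonal entries is $1$ and no non-empty proper subproduct is $1$. For such $q$ we consider the smooth varieties
\[
X_B=\Phi^{-1}(qU)/B,\qquad\text{and, if $q$ is central,}\qquad X_G=\Phi^{-1}(q)/G.
\]
The second is the multiplicative quiver variety. The first is its version with a complete flag at each vertex. We write $X$ for either.

An element $\lambda\in(\C^\times)^{Q_1}$ plays two roles. It acts on $X$ by $(a_e,b_e)\mapsto(\lambda_ea_e,\lambda_e^{-1}b_e)$. It also defines a local system $L_\lambda$ on $X$, namely the pullback along $(\delta_e)\colon X\to(\C^\times)^{Q_1}$ of the rank one local system with monodromy $\lambda$. A finite subgroup $\Gamma\subset(\C^\times)^{Q_1}$ thus gives an abelian cover $X[\Gamma]\to X$, along which the constant sheaf pushes forward to $\bigoplus_{\lambda\in\Gamma}L_\lambda$. The torus action lifts to $X[\Gamma]$ because the $\delta_e$ are invariant.

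\begin{theorem}[Topological mirror symmetry]\label{thm:mirror}
Let $\Gamma,\Gamma'\subset(\C^\times)^{Q_1}$ be finite subgroups. If $X=X_G$, assume that their orders are prime to $\gcd(d)$. Then the orbifolds
\[
\bigl[X[\Gamma]/\Gamma'\bigr]\qquad\text{and}\qquad\bigl[X[\Gamma']/\Gamma\bigr]
\]
have the same stringy mixed Hodge numbers in every cohomological degree.
\end{theorem}

We deduce this from a statement about one local system at a time.

\begin{theorem}\label{thm:main}
Let $\lambda\in(\C^\times)^{Q_1}$ satisfy $\lambda^n=1$. If $X=X_G$, assume that $n$ is prime to $\gcd(d)$. Let $F$ run over the components of the fixed locus $X^\lambda$, and write $\codim F=2r_F$.
\begin{enumerate}
\item[(a)] The groups $H^i_c(X,L_\lambda)$ and $H^i_c(F,\C)$ are of Hodge--Tate type, and for all $i,j$
\[
\dim\Gr^W_{2j}H^i_c(X,L_\lambda)=\sum_F\dim\Gr^W_{2j-2r_F}H_c^{i-2r_F}(F,\C).
\]
\item[(b)] If $X=X_B$, then for every prime $\ell\nmid n$ there is an isomorphism
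\[
H^i_c(X,L_\lambda)\simeq\bigoplus_FH_c^{i-2r_F}(F)
\]
of cohomology groups with coefficients in $\Z_\ell[\zeta_n]$.
\end{enumerate}
\end{theorem}

For example, take one vertex and $g$ invertible loops, and put $A_e=a_e$ and $B_e=1+b_ea_e$. For a suitable order we get $\Phi=\prod_e[A_e,B_e]$. If $q$ has distinct eigenvalues, then $X_B$ is a character variety of the once-punctured surface of genus $g$. Here $\lambda$ acts by tensoring with a rank one local system, and $L_\lambda$ is a summand of the cover that leads to the $\SL_d$-character variety. So in this case Theorem \ref{thm:main} is the Betti form of the refined Hausel--Thaddeus identity, including torsion prime to $n$.

\subsubsection*{Strategy}
Write $\lambda_e=\zeta_n^{m_e}$. The cocharacter $m$ gives a $\Gm$-action on $X$ with moment map $f=\prod\delta_e^{m_e}$: the symplectic form \cite{VdB,Ya} takes the generating vector field to $\pm\dlog f$. In characteristic $p$ that vector field vanishes exactly on the fixed locus of $\mu_p$. Hence the fixed locus of $\mu_p$ becomes the critical locus of $f$ modulo $p$.

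If $p\mid n$, then $L_\lambda$ is wildly ramified along the special fibre. Its nearby cycles obey a stationary phase principle: they form a rank one sheaf on the fixed locus, in degree equal to the codimension (Theorem \ref{thm:phase}). This degree accounts for the fermionic shift.

Since $X$ is not proper, we must also show that the nearby cycles compute its cohomology. Theorem \ref{thm:abstract} proves this for any variety with a suitable cell decomposition. Sections \ref{sec:quiver} and \ref{sec:cells} verify the hypotheses for quivers.

\subsubsection*{Previously known cases and sources}
For Higgs bundles the conjecture of \cite{HT} was proved in \cite{GWZ}, and again by Maulik--Shen \cite{MS}. For character varieties, an identity of $E$-polynomials by Hausel--Mereb--Rodriguez-Villegas is announced in \cite{GWZ}. For closed surfaces the weight filtration is accessible from the Higgs side through the $P=W$ theorem for $\SL_n$. See \cite{dCMS} for prime rank, the preprint \cite{OA} for composite rank, and the preprint \cite{Su} for other groups. We know of no earlier result for general quivers.

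Our cell decomposition adapts Mellit's decomposition of character varieties \cite{Me}, which builds on Deodhar's \cite{De}. The passage from $X_B$ to $X_G$ through the Springer resolution also follows \cite{Me}. Covering quivers describe fixed loci as in Reineke \cite{Re}. That $\dlog f$ governs the ramification of a Kummer character is part of Kato's theory \cite{Ka}. Lemma \ref{lem:model} is a mixed characteristic analogue of dimensional reduction, see \cite{Da}.

\subsubsection*{Scope}
Our results do not supersede \cite{GWZ}. The coprimality hypothesis excludes the twisted character variety of a closed surface, whose parameter stops being generic modulo the relevant primes. We also prove nothing about non-generic $q$ or about derived categories.

\subsubsection*{Conventions}
Schemes are separated and of finite type over the base. Dimensions are relative dimensions, and fixed loci are scheme-theoretic. We identify permutations with permutation matrices and write $|w|$ for the length of $w$.

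\section{Wild nearby cycles}

\subsection{Kummer sheaves}
Let $\Oo$ be the ring of integers of a finite extension of $\Q_p$. We enlarge it freely, and \emph{Galois-equivariant} means equivariant for an open subgroup of the Galois group. The geometric fibres of an $\Oo$-scheme $X$ are written $X_{\bar\eta}$ and $X_{\bar s}$.

Fix $n=p^kn'$ with $k\ge1$ and $p\nmid n'$, and a prime $\ell\nmid n$. Let $\Lambda$ be $\Z_\ell[\zeta_n]$ or its fraction field. Let $\Ku$ be a Kummer $\Lambda$-sheaf of order $n$ on the generic fibre of $\Gm$.

The nearby cycles functor $R\Psi$ commutes with smooth pullback, with proper pushforward, and with tensoring by lisse sheaves on $X$ \cite[XIII]{SGA7}. It also commutes with external tensor products \cite[Theorem 4.7]{Il}. For a compactification $j$ of $X$, the map $j_!R\Psi\to R\Psi j_!$ gives a natural morphism
\[
c_X\colon R\Gamma_c(X_{\bar s},R\Psi L)\longrightarrow R\Gamma_c(X_{\bar\eta},L).
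\]
It is compatible with proper pushforward, but in general it is not an isomorphism.

\begin{lemma}\label{lem:kummer}
If $\Ku'$ is a power of $\Ku$ whose order is divisible by $p$, then $R\Psi\Ku'=0$.
\end{lemma}
\begin{proof}
The prime-to-$p$ part of $\Ku'$ is lisse over $\Oo$, so we may assume that $\Ku'$ has order $p^j>1$. The $p^j$-th power map $[p^j]$ of $\Gm$ is finite, and it is radicial on the special fibre. Hence $R\Psi[p^j]_*\Lambda=\Lambda$. The constant summand of $[p^j]_*\Lambda$ accounts for all of this, and $\Ku'$ is another summand.
\end{proof}

Let $\No\subset\mathbb A^2_\Oo$ be the locus where $1+xy$ is invertible, and let $\Di=\{x=0\}\simeq\mathbb A^1$.

\begin{lemma}\label{lem:model}
Let $L=(1+xy)^*\Ku'$ with $\Ku'$ as above. Then $R\Psi L$ is the skyscraper $\Lambda(-1)[-2]$ at the origin. The identification can be chosen so that the base change map $(R\Psi L)|_\Di\to R\Psi(L|_\Di)=\Lambda_\Di$ is the Gysin map of the origin in $\Di$.
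\end{lemma}
\begin{proof}
Put $z=1+xy$, and let $j$ be the open immersion of $\No$ into $\{xy=(z-1)w^2\}\subset\mathbb P^2\times\Gm$. This family of conics is smooth over $\Gm$ away from the origin of $\No$, and the boundary consists of two sections. By Lemma \ref{lem:kummer}, $R\Psi j_!L$ is supported at the origin.

By proper base change its stalk is the stalk at $1\in\Gm$ of $R\Psi(Rz_!L)$. The open set $\No\setminus\Di$ is $\Gm^2$ with coordinates $x,z$. Its contribution to $Rz_!L$ is $\Ku'\otimes R\Gamma_c(\Gm)$, which has no nearby cycles. So restriction to $\Di$ identifies the stalk with $R\Gamma_c(\Di,\Lambda)=\Lambda(-1)[-2]$. In other words, the base change map becomes an isomorphism after applying $R\Gamma_c(\Di_{\bar s},-)$. By purity it is a multiple of the Gysin map, and therefore a unit multiple.
\end{proof}

\subsection{A Morse lemma}

\begin{lemma}\label{lem:morse}
Let $\mu_p$ act on a smooth $\Oo$-scheme $X$, with fixed locus $F$ of codimension $2r$. Let $f$ be an invariant unit such that the zero scheme of $\dlog f$ on $X_{\bar s}$ is $F_{\bar s}$. Let $o\in F_{\bar s}$ be a closed point.
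\begin{enumerate}
\item[(a)] \'Etale locally at $o$ we have $X=F\times\No^r$ and $f=f|_F\cdot\prod_{i=1}^r(1+x_iy_i)$.
\item[(b)] Let $Z\ni o$ be a stable locally closed subscheme with a smooth invariant morphism to a smooth $\Oo$-scheme $S$, and assume that $f|_Z$ is pulled back from $S$. Then $Z\cap F$ has codimension at most $r$ in $Z$ at $o$. If equality holds, we can arrange in (a) that $Z=(Z\cap F)\times\Di^r$.
\end{enumerate}
\end{lemma}
\begin{proof}
The local ring at $o$ is graded by $\Z/p$. Homogeneous \'etale coordinates identify $X$, \'etale locally, with $F\times\mathbb A^{2r}$, where the coordinates on $\mathbb A^{2r}$ are those of non-zero degree. They generate the ideal $J$ of $F$. We work in the strict henselisation.

Put $\nu=f/(f|_F)$. By invariance the normal derivatives of $f$ vanish along $F$, so $\nu-1\in J^2$. On the special fibre the partial derivatives of $f$ generate $J$, and those in the direction of $F$ lie in $J^2$. Hence the normal Hessian of $\nu$ is non-degenerate at $o$.

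In (a), the quadratic part of $\nu-1$ at $o$ is therefore hyperbolic. Choose linear coordinates $x,y$ on $\mathbb A^{2r}$, with $r$ of each kind, such that it vanishes on $\{x=0\}$.

In (b), choose the homogeneous coordinates to be $(t,u,v,x,y)$. Here $t,u,v$ have degree zero, $t$ lifts coordinates on $S$, and $Z=\{v=x=0\}$. As $f|_Z$ depends only on $t$, we have $\nu|_Z=1$. Thus the $y$-directions are isotropic for the Hessian, and there are at most $r$ of them. This is the asserted inequality. Assume from now on that there are exactly $r$.

In both cases we can write
\[
\nu-1=y^{\top}Ay+y^{\top}Mx+x^{\top}Cx,
\]
where $M$ is invertible and $A$ vanishes at $o$. In case (b) the entries of $A$ can be taken in $(v)$. Substitute $x=\Theta y$ in $A$, $M$ and $C$, for an unknown matrix $\Theta$ independent of $x$. By Hensel's lemma the equation $A+M\Theta+\Theta^{\top}C\Theta=0$ has a unique solution vanishing at $o$. In case (b), uniqueness shows that its entries lie in $(v)$.

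Replace $x$ by $x-\Theta y$. This preserves the equations of $F$ and $Z$, and now $\nu=1$ on $\{x=0\}$. So $\nu-1=\sum x_iy_i'$ with $y'_i\in J$. The $y_i'$ can replace the $y_i$ as coordinates, because the Hessian is non-degenerate. Finally, $\nu=\prod_i(1+x_iy_i'')$ for $y_i''=y_i'/(1+\sum_{l<i}x_ly_l')$.
\end{proof}

\section{Mirror symmetry for abstract Betti systems}

\subsection{Stationary phase}

\begin{definition}\label{def:system}
An \emph{abstract Betti system} of level $p^k$ is a smooth $\Oo$-scheme $X$ with a $\Gm$-action and an invariant unit $f$, such that the smooth subschemes $X_j=X^{\mu_{p^j}}$ satisfy the following.
\begin{enumerate}
\item[(a)] For $0\le j\le k$, the components of $X_j$ have even dimension. Up to a locally constant unit, $f|_{X_j}=f_j^{p^j}$ for an invariant unit $f_j$ on $X_j$.
\item[(b)] For $0\le j<k$, the zero scheme of $\dlog f_j$ on $(X_j)_{\bar s}$ is $(X_{j+1})_{\bar s}$.
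\end{enumerate}
We put $L=f^*\Ku$ and $F=X_k$, and write $F^r$ for the part of $F$ of codimension $2r$.
\end{definition}

By (a), the sheaf $L|_F$ extends to a lisse sheaf on $F$ over $\Oo$. We denote the extension by the same symbol.

\begin{theorem}[Stationary phase]\label{thm:phase}
The complex $R\Psi L$ is supported on $F_{\bar s}$. On $F^r_{\bar s}$ it is a lisse sheaf $\mathcal H$ of rank one, placed in degree $2r$.
\end{theorem}
\begin{proof}
Let $o\in X_{\bar s}$ be a closed point, and let $j\le k$ be maximal with $o\in X_j$. Apply Lemma \ref{lem:morse}(a) to $(X_0,f_0),\dots,(X_{j-1},f_{j-1})$ in turn. \'Etale locally at $o$, and up to a constant, this gives
\begin{equation}\label{eq:normal}
X=X_j\times\No^r,\qquad f=f_j^{p^j}\prod_{i=1}^r(1+x_iy_i)^{p^{j_i}}\quad\text{with all } j_i<j.
\end{equation}
So $L$ is an external tensor product, and Lemma \ref{lem:model} applies to its last $r$ factors. If $j<k$, then $f_j$ is smooth at $o$, and the first factor has no nearby cycles by Lemma \ref{lem:kummer}. If $j=k$, the first factor is lisse over $\Oo$. The K\"unneth formula gives the result.
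\end{proof}

\subsection{Cells}
A smooth morphism $\pi$ of relative dimension $e$ is called \emph{acyclic} if the trace map $R\pi_!\Lambda\to\Lambda(-e)[-2e]$ is an isomorphism. This can be checked on geometric fibres.

\begin{definition}\label{def:cell}
A \emph{cell} of $(X,f)$ is a $\Gm$-stable locally closed subscheme $Z$ with an equivariant acyclic morphism $\pi\colon Z\to S$ to a split torus. We require that $\Gm$ acts on $S$ by translation through a cocharacter $\xi$, that $f|_Z$ is a constant multiple of $\kappa\circ\pi$ for a character $\kappa$, and that the following hold.
\begin{enumerate}
\item[(a)] $p^k$ divides $\xi$ if and only if it divides $\kappa$.
\item[(b)] If it does, then $Z\cap F\to S$ is acyclic, and $\codim_Z(Z\cap F)\ge r$, where $Z\cap F\subset F^r$.
\end{enumerate}
We say that $(X,f)$ is \emph{paved} if $X$ has a finite filtration by closed subsets whose successive differences underlie cells.
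\end{definition}

\begin{theorem}\label{thm:abstract}
Let $(X,f)$ be a paved abstract Betti system. Then $c_X$ and $c_F$ are isomorphisms for $L$, and $\mathcal H\simeq L(-r)$ on $F^r_{\bar s}$, Galois-equivariantly. Hence there is a Galois-equivariant isomorphism
\[
R\Gamma_c(X_{\bar\eta},L)\simeq\bigoplus_rR\Gamma_c(F^r_{\bar\eta},L)(-r)[-2r].
\]
\end{theorem}
\begin{proof}
The filtration of $X$ filters the source and the target of $c_X$ compatibly. The graded piece of $c_X$ attached to a cell $Z$ is
\begin{equation}\label{eq:graded}
R\Gamma_c\bigl(Z_{\bar s},(R\Psi L)|_Z\bigr)\xrightarrow{\ \beta\ }R\Gamma_c\bigl(Z_{\bar s},R\Psi(L|_Z)\bigr)\xrightarrow{\ c_Z\ }R\Gamma_c(Z_{\bar\eta},L),
\end{equation}
where $\beta$ comes from the base change map. We show that the composite is an isomorphism.

Suppose that $p^k$ divides neither $\xi$ nor $\kappa$. Then $Z$ does not meet $F$, so the source vanishes by Theorem \ref{thm:phase}. The target vanishes because $\kappa^*\Ku$ is a non-trivial Kummer sheaf on a torus.

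Suppose that $p^k$ divides both. Then $L|_Z$ is the pullback of a Kummer sheaf on $S$ of order prime to $p$. Hence it is lisse over $\Oo$, and $c_Z$ and $c_{Z\cap F}$ are isomorphisms.

Each $f_j|_{Z\cap X_j}$ is locally a constant multiple of $(\kappa/p^j)\circ\pi$. So Lemma \ref{lem:morse}(b) applies at every step in the proof of Theorem \ref{thm:phase}. It gives
\[
\codim_{Z\cap X_j}(Z\cap X_{j+1})\le\tfrac12\codim_{X_j}X_{j+1}\qquad(0\le j<k).
\]
By Definition \ref{def:cell}(b), all of these are equalities. We may therefore assume that $Z=(Z\cap F)\times\Di^r$ in the chart \eqref{eq:normal}.

Let $\iota\colon Z\cap F\to Z$ be the inclusion. The base change map has the form $\iota_*(\mathcal H|_{Z\cap F})[-2r]\to L|_Z$. By adjunction and purity it corresponds to a Galois-equivariant map
\begin{equation}\label{eq:orient}
\mathcal H|_{Z\cap F}\longrightarrow L(-r)|_{Z\cap F}.
\end{equation}
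This is an isomorphism by Lemma \ref{lem:model} and the K\"unneth formula. Thus $\beta$ is the Gysin map of $\iota$. It is an isomorphism because $Z$ and $Z\cap F$ are both acyclic over $S$.

This proves the claim for $c_X$. The claim for $c_F$ follows from those for the $c_{Z\cap F}$, since $L|_F$ is lisse over $\Oo$. Finally, the maps \eqref{eq:orient} identify $\mathcal H$ with $L(-r)$ on a dense open subset of $F^r_{\bar s}$. The identification extends because both sheaves are lisse and $F^r_{\bar s}$ is smooth.
\end{proof}

\section{Multiplicative quiver varieties}\label{sec:quiver}

In this section and the next, the base is any reduced scheme over which $q$ is generic at every geometric point. Let $P$ be $B$ or $G$, with unipotent radical $U_P$ and Lie algebra $\mathfrak p$. A bar denotes the quotient by the scalars $\Gm$. Put $Y=\Phi^{-1}(qU_P)$, so that $X=Y/\bar P$.

Fix $m\in\Z^{Q_1}$. Let $\Gm$ act with weight $m_e$ on $a_e$ and weight $-m_e$ on $b_e$, and put $f=\prod\delta_e^{m_e}$.

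\subsection{Critical points}

\begin{lemma}\label{lem:multiplier}
Consider a point of $R$ with values in a ring $A$, and let $\phi\in\mathfrak g(A)$. Then $\dlog f=\tr(\phi\,d\Phi\,\Phi^{-1})$ at this point if and only if
\begin{equation}\label{eq:multiplier}
\phi a_e-a_e\phi=m_ea_e,\qquad\phi b_e-b_e\phi=-m_eb_e\qquad\text{for all }e.
\end{equation}
\end{lemma}
\begin{proof}
Number the half-arrows in order. Put $\Phi_j=g_1\cdots g_j$ and $\phi_j=\Phi_{j-1}^{-1}\phi\Phi_{j-1}$. Then $\tr(\phi\,d\Phi\,\Phi^{-1})=\sum_j\tr(\phi_j\,dg_j\,g_j^{-1})$.

Fix an arrow $e$ and drop its index. Put $s=1+ab$ and $s'=1+ba$, and set $\alpha=(\phi_{e^+})_{h(e)}-m_e$ and $\beta=(\phi_{e^-})_{t(e)}$. The part of the identity that involves $da$ and $db$ is
\[
\tr(\alpha\,ds\,s^{-1})=\tr(\beta s'^{-1}ds').
\]
Comparing coefficients, and using $s'b=bs$ and $as'=sa$, this says
\[
(bs^{-1})\alpha=\beta(bs^{-1}),\qquad\alpha(sa)=(sa)\beta.
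\]
These relations force $\alpha$ to commute with $(sa)(bs^{-1})=ab$. They are therefore equivalent to $b\alpha=\beta b$ and $\alpha a=a\beta$.

If this holds for all arrows, then each $\phi_j$ commutes with $g_j$. Hence all $\phi_j$ equal $\phi$, which gives \eqref{eq:multiplier}. Conversely, \eqref{eq:multiplier} implies that $\phi$ commutes with all $g_j$. So again $\phi_j=\phi$, and the relations hold.
\end{proof}

Every geometric point of $Y$ is a simple representation of the doubled quiver. Indeed, the determinant of $\Phi$ on a subrepresentation is $1$, and it is a subproduct of the entries of $q$. The simple locus of $R$ is a $\bar G$-torsor over its geometric quotient. So $X$ is a scheme and $Y\to X$ is a $\bar P$-torsor.

By Lemma \ref{lem:multiplier} with $m=0$, the image of $d\Phi$ has codimension one at points of $Y$. Hence $\Phi\colon R\to\{\det=1\}$ is smooth along $Y$. It follows that $X$ is smooth, and
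\begin{equation}\label{eq:dimX}
\dim X=2(\Delta-\dim P+1),\qquad\text{where }\Delta=\sum_ed_{t(e)}d_{h(e)}.
\end{equation}

\subsection{Fixed loci}
Let $N\ge1$, prime to $\gcd(d)$ if $P=G$. The covering quiver $\tilde Q$ has vertex set $Q_0\times\Z/N$ and arrows
\[
(e,c)\colon(t(e),c)\to(h(e),c-m_e).
\]
We order its half-arrows compatibly with those of $Q$, and require an arrow to be invertible if its image is.

A \emph{colouring} is a map $\chi$ from the standard basis of $\bigoplus V_i$ to $\Z/N$. We view it both as a cocharacter and as a character of $T$ modulo $N$. A superscript $\chi$ denotes fixed points of $(\chi,m)\colon\mu_N\to T\times\Gm$. The scheme $Y^\chi$ is the scheme $Y$ for $\tilde Q$, with the same $q$. Its dimension vector $\tilde d$ counts the basis vectors of each colour.

\begin{lemma}\label{lem:fixed}
We have $X^{\mu_N}=\bigsqcup_\chi Y^\chi/\overline{P^\chi}$. Here $\chi$ runs over colourings up to adding a constant and, if $P=G$, up to the Weyl group. On each piece, $\Gm/\mu_N$ acts through some $\tilde m\in\Z^{\tilde Q_1}$. If $\tilde f$ is the unit attached to $\tilde m$, then $f$ is a constant multiple of $\tilde f^N$.
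\end{lemma}
\begin{proof}
A point of $Y$ over a fixed point determines a homomorphism $\mu_N\to\bar P$. Since $\mu_N$ is diagonalisable, this homomorphism is \'etale locally conjugate to a constant one with values in $\bar T$, that is, to a colouring modulo constants.

If $P=B$, its centraliser in $\bar P$ is $\overline{P^\chi}$. If $P=G$, an element of the centraliser may also shift all colours by a constant that preserves $\tilde d$. The order of such a shift divides both $N$ and $\gcd(d)$, so the shift is trivial. This proves the first claim.

Represent colours by $0,\dots,N-1$. For an arrow $\tilde e$ over $e$ from colour $c$ to colour $c'$, put $\tilde m_{\tilde e}=(m_e+c'-c)/N$. These are the weights of the residual action, and
\[
f=\tilde f^N\prod_{\tilde e}\delta_{\tilde e}^{\,c-c'}=\tilde f^N\prod_{(i,c)}\det(\Phi|V_{i,c})^{-c}.
\]
The last product is constant on $Y^\chi$.
\end{proof}

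\begin{proposition}\label{prop:system}
Let the base be $\Oo$, with $p\nmid\gcd(d)$ if $P=G$. Then $(X,f)$ is an abstract Betti system of level $p^k$ for every $k$.
\end{proposition}
\begin{proof}
Condition (a) follows from Lemma \ref{lem:fixed} and \eqref{eq:dimX}. After passing to covering quivers, it suffices to check (b) for $j=0$.

The map $\Phi$ is smooth along $Y$, and $\mathfrak p$ is the annihilator of $\operatorname{Lie}U_P$ under the trace form. So $\dlog(f|_Y)$ vanishes at an $A$-point of $Y$ if and only if $\dlog f=\tr(\phi\,d\Phi\,\Phi^{-1})$ at that point for some $\phi\in\mathfrak p(A)$. By Lemma \ref{lem:multiplier}, this means that the vector field generating the $\Gm$-action vanishes at the image point of $X$. In characteristic $p$, the zero scheme of this vector field is $X^{\mu_p}$.
\end{proof}

\section{A cell decomposition}\label{sec:cells}

In this section $P=B$, and $\mathbb T=T\times\Gm$.

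\subsection{The strata}
Fix an arrow, and let $a\colon V\to V'$ have rank $r$. Split the standard bases into consecutive blocks $V=K\oplus I$ and $V'=I\oplus C$, with $\dim I=r$. We write $U_K$, $U_I$ and $U_C$ for the unipotent upper triangular groups of the blocks. For $\sigma\in\Gm^r$, let $a_0(\sigma)$ be zero on $K$ and $\operatorname{diag}(\sigma)$ on $I$.

The $B\times B$-orbits of rank $r$ maps are indexed by pairs of permutations $(x,y)$. Here $x$ permutes the basis of $V$ and is increasing on $K$ and on $I$, while $y$ permutes the basis of $V'$ and is increasing on $C$. An element of such an orbit is uniquely of the form
\[
a=u'y\,a_0(\sigma)\,x^{-1}u^{-1},\qquad u'\in U\cap yU^-y^{-1},\quad u\in(U\cap xU^-x^{-1})\cdot xU_Ix^{-1}.
\]
This is the Bruhat decomposition, applied to $\ker a$ and to the image of the standard flag.

We call $uxB$ and $u'yB$ the flags \emph{adapted} to $e^-$ and $e^+$. The first consists of the intersections of $\ker a$ with the standard flag, followed by its sums with the standard flag. The second consists of the image of the standard flag, followed by the sums of $\operatorname{im}a$ with the standard flag.

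Write $b=ux\,b'\,y^{-1}u'^{-1}$ and $h=1+b'_{II}\sigma$. Then $g_{e^+}$ is the conjugate of $k^+$ by $u'y$, and $g_{e^-}$ is the conjugate of $(k^-)^{-1}$ by $ux$, where
\[
k^+=\begin{pmatrix}\sigma h\sigma^{-1}&\sigma b'_{IC}\\0&1\end{pmatrix},\qquad
k^-=\begin{pmatrix}1&b'_{KI}\sigma\\0&h\end{pmatrix}.
\]
Define $z\in S_r$ and $\theta\in\Gm^r$ by $h\in U_I\,z\theta\,U_I$.

\begin{construction}\label{con:strata}
Fix $(r,x,y,z)$ for every arrow. This defines a stratum $R_0\subset R$. Let $\mathcal F_j$ be the flag adapted to the $j$-th half-arrow. The flags
\[
\Phi_{j-1}B,\quad\Phi_{j-1}\mathcal F_j,\quad\Phi_j\mathcal F_j,\quad\Phi_jB
\]
have consecutive relative positions $y,z,y^{-1}$ for a half-arrow $e^+$, and $x,z^{-1},x^{-1}$ for a half-arrow $e^-$. Choose a reduced word for each of these permutations, and insert the corresponding minimal galleries. We obtain a gallery from $B$ to $\Phi B$ of length $2l$, where $l=\sum_e(|x|+|y|+|z|)$.

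Now fix also the position $w$ of each flag in the gallery relative to $B$. A step of type $s$ either takes $w$ to $ws$, going \emph{up} or \emph{down} in length, or it \emph{stays} at $w$. We keep only the sequences that end at $w=1$, and denote the resulting stratum by $Z^\natural\subset R_0$. On it $\Phi$ lies in $B$. Let $\rho\colon Z^\natural\to T$ be the diagonal part of $\Phi$, and put $Z=\rho^{-1}(q)$.
\end{construction}

The strata $Z$ are stable under $B\times\Gm$ and partition $Y$. Ordered lexicographically by Bruhat closure, they are the successive differences of a filtration by closed subsets.

To a stratum we attach a word. It is the concatenation, over the half-arrows, of
\[
y\cdot z\cdot\theta^+\cdot y^{-1}\quad\text{or}\quad x\cdot\theta^{-1}\cdot z^{-1}\cdot x^{-1},\qquad\text{where }\theta^+_i=\sigma_{z(i)}\theta_i\sigma_i^{-1},
\]
with each permutation spelled out by its reduced word. We call $\theta^+$ and $\theta^{-1}$ \emph{torus letters}. The position $w$ does not change at a torus letter.

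Define a second permutation $w'$ along the word. It starts at $1$. It is multiplied on the right by $s$ at every letter $s$, by $z^{-1}$ at $\theta^+$, and by $z$ at $\theta^{-1}$.

\begin{proposition}\label{prop:strata}
Let $\Sigma$ be the torus with coordinates $\sigma,\theta$ for each arrow and one coordinate $c$ for each stay. There are linear representations $A,A'$ of $\mathbb T$ and an equivariant isomorphism $Z^\natural\times A\simeq\Sigma\times A'$ with the following properties.
\begin{enumerate}
\item[(a)] $\delta_e=\pm\prod_i\theta_i$.
\item[(b)] $\rho=\prod wtw^{-1}$, where $w$ is the current position. Here $t$ runs over the torus letters and over one element $\operatorname{diag}(c,-c^{-1})$, in positions $i,i+1$, for each stay of type $(i,i+1)$.
\item[(c)] $\mathbb T$ acts on $\Sigma$ by translations. A cocharacter $(\chi,m)$ has weight $m_e+\chi y(i)-\chi x(i)$ on $\sigma_i$ and weight $\chi xz(i)-\chi x(i)$ on $\theta_i$. On the coordinate of a stay of type $(i,i+1)$ it has weight $\chi w'(i)-\chi w'(i+1)$, with $w'$ taken before the step.
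\item[(d)] $\dim Z^\natural=\Delta+\frac12\dim\Sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
The stratum $R_0$ is the product of the torus of all $(\sigma,\theta)$ with a linear representation. An arrow contributes $\dim V\dim V'+|x|+|y|+|z|+r$ to its dimension, so $\dim R_0=\Delta+l+\sum r$.

We first show that, after adding or removing linear factors, $\Phi U$ is given by the word above with a free variable in $U$ before each letter. The gallery will be given by the partial products of this word. We proceed in three steps.

\emph{Step 1.} Take one copy of $U$ for each half-arrow. The product acts on $R_0$ by
\[
a_e\mapsto\gamma_{e^+}a_e\gamma_{e^-}^{-1},\qquad b_e\mapsto\gamma_{e^-}b_e\gamma_{e^+}^{-1}.
\]
This conjugates $g_j$ by $\gamma_j$ and fixes $\sigma$ and $\theta$. We pull back along the action map, which is isomorphic to a projection. After a change of variables, the $\gamma_j$, $u$ and $u'$ combine into one free element of $U$ before each factor $yk^+y^{-1}$ or $x(k^-)^{-1}x^{-1}$.

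\emph{Step 2.} Insert arbitrary elements of $U$ on both sides of $k^+$ and of $k^-$. We claim that they can be absorbed by an automorphism of the other variables. Their components at the other vertices commute with the whole factor and can be moved out.

At the head we have $yU_Cy^{-1}\subset U$. So the $U_C$-components can be moved into the free variables of Step 1. The remaining components lie in $U_I\ltimes\operatorname{Hom}(C,I)$. They replace $h$ by a two-sided $U_I$-translate $h'$, and change $b'_{IC}$ by an invertible affine map.

At the tail we have $x(U_K\times U_I)x^{-1}\subset U$. So we can move factors from $U_K\times U_I$ into the free variables, in such a way that the diagonal blocks become $1$ and $h'$. This changes $b'_{KI}$ by an invertible affine map, and proves the claim.

\emph{Step 3.} The unipotent factors in the Bruhat decompositions of $k^\pm$ can now be absorbed by their free neighbours. This leaves $z\theta^+$ and $\theta^{-1}z^{-1}$. The parameters that no longer occur form a linear factor.

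For a reduced word $v=s_1\cdots s_e$, both multiplication maps $U^2\to UvU$ and $U^{e+1}\to Us_1U\cdots s_eU$ are equivariantly trivial bundles over $UvU$ with linear fibres. So we may insert free variables between the simple reflections. We may also insert them before torus letters, since $T$ normalises $U$.

All these changes are equivariant if $\tau\in T$ acts on each free variable by conjugation with $w'^{-1}\tau w'$.

Now read the word from the left. Write the part already read as $u_1\omega u_2$, with $u_1,u_2\in U$ and $\omega$ a monomial matrix with permutation $w$. Absorb $u_2$ into the next free variable. A torus letter $t$ replaces $\omega$ by $\omega t$. Before a reflection $s=s_\alpha$, every part of the free variable except its root factor $x_\alpha(c)$ can be moved to the right of $s$. There are three cases.
\begin{itemize}
\item If $w\alpha>0$, then $c$ is arbitrary and the step goes up, to $\omega s$.
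\item If $w\alpha<0$ and $c=0$, the step goes down, to $\omega s$.
\item If $w\alpha<0$ and $c$ is invertible, the step stays, and $\omega$ becomes $\omega\operatorname{diag}(c,-c^{-1})$. This is because
\[
\begin{pmatrix}c&1\\1&0\end{pmatrix}=\begin{pmatrix}1&0\\c^{-1}&1\end{pmatrix}\begin{pmatrix}c&0\\0&-c^{-1}\end{pmatrix}\begin{pmatrix}1&c^{-1}\\0&1\end{pmatrix}.
\]
\end{itemize}
This gives the isomorphism, together with (a), (b) and (c).

The codimension of $Z^\natural$ in $R_0$ is the number of down steps. This equals the number of up steps, and hence equals $l-\frac12\#\{\text{stays}\}$. Since $\dim\Sigma=2\sum r+\#\{\text{stays}\}$, we obtain (d).
\end{proof}

\subsection{Self-duality of the strata}
We ignore the signs in (a) and (b), and regard $f$ and $\rho$ as homomorphisms on $\Sigma$ when we speak of characters and kernels.

\begin{lemma}[Key Lemma]\label{lem:key}
Let $\chi$ be a colouring modulo $N$. The cocharacter of $\Sigma$ induced by $(\chi,m)$ vanishes modulo $N$ if and only if the character $f\cdot(\chi\circ\rho)$ of $\Sigma$ vanishes modulo $N$.
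\end{lemma}
\begin{proof}
Consider the following conditions on a sequence of colourings along the word.
\begin{enumerate}
\item At every stay of type $s$, the colouring is $s$-invariant.
\item At every torus letter, it is $z$-invariant.
\item For every arrow $e$, its values on the block $I$ at $\theta^+$ are its values on the block $I$ at $\theta^{-1}$, minus $m_e$.
\end{enumerate}
By Proposition \ref{prop:strata}(c), the cocharacter vanishes if and only if the sequence $\chi w'$ satisfies these conditions.

Let $\chi^+$ and $\chi^-$ be the restrictions of $\chi w$ to $I$ at the letters $\theta^+$ and $\theta^{-1}$. By (a) and (b), the exponents of $c$, $\sigma_{z(i)}$ and $\theta_i$ in $f\cdot(\chi\circ\rho)$ are
\[
\chi w(i)-\chi w(i+1),\qquad\chi^+(i)-\chi^+(z(i)),\qquad m_e+\chi^+(i)-\chi^-(i).
\]
So the character vanishes if and only if the sequence $\chi w$ satisfies the same conditions.

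The recursions for $w$ and $w'$ differ only by $s$ at stays and by $z^{\pm1}$ at torus letters. Hence, if one of the two sequences satisfies (1) and (2), induction along the word shows that they coincide.
\end{proof}

Suppose that $Z$ is non-empty, and take $m=0$. If $\chi$ acts trivially on $\Sigma$, then it fixes a point of $Z$, by Proposition \ref{prop:strata}. Since $\bar B$ acts freely, $\chi$ is then constant. By Lemma \ref{lem:key}, both
\[
X_*(\bar T)\to X_*(\Sigma)\qquad\text{and}\qquad X^*(T^1)\to X^*(\Sigma),\qquad T^1=\ker(\det\colon T\to\Gm),
\]
are injective modulo every $N$. So $\bar T$ is a subtorus of $\Sigma$, and $\rho\colon\Sigma\to T^1$ is a split surjection. It follows that
\begin{equation}\label{eq:product}
\Sigma/\bar T\simeq S\times T^1\quad\text{over }T^1,\qquad\text{where } S=\ker\rho/\bar T\text{ is a split torus.}
\end{equation}

\begin{proposition}\label{prop:paved}
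Over $\Oo$, the non-empty schemes $Z/\bar B$ are cells. Hence $(X_B,f)$ is paved.
\end{proposition}
\begin{proof}
Let $\Sigma_q\subset\Sigma$ be the fibre over $q$, so that $Z\times A\simeq\Sigma_q\times A'$. Maps from an affine space to a torus are constant, so we obtain a $U$-invariant map $Z\to\Sigma_q$. It is acyclic, and hence so is the induced map $Z/\bar B\to\Sigma_q/\bar T\simeq S$.

Put $N=p^k$. The cocharacter $\xi$ of $S$ is divisible by $N$ if and only if some $(\chi,m)$ acts trivially on $\Sigma$. The character $\kappa$ is divisible by $N$ if and only if some $f\cdot(\chi\circ\rho)$ vanishes modulo $N$. So Definition \ref{def:cell}(a) follows from Lemma \ref{lem:key}.

Suppose that such a $\chi$ exists. It is unique up to a constant, so the fixed locus of $Z/\bar B$ is $Z^\chi/\overline{B^\chi}$. This is acyclic over $S$, because $Z^\chi\times A^\chi\simeq\Sigma_q\times A'^\chi$.

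It remains to check the codimension. Proposition \ref{prop:strata}(d) and \eqref{eq:dimX} give
\begin{equation}\label{eq:half}
2\dim(Z/\bar B)-\dim X=\dim\Sigma-2\dim T+2.
\end{equation}
We claim that $Z^\chi$ lies in a single stratum for $\tilde Q$, formed with suitable reduced words, which has the same total rank $\sum r$ and the same number of stays. The right hand side of \eqref{eq:half} is then the same for that stratum. So the claim implies
\[
2\dim(Z^\chi/\overline{B^\chi})-\dim(Y^\chi/\overline{B^\chi})\le2\dim(Z/\bar B)-\dim X,
\]
which is the inequality in Definition \ref{def:cell}(b).

To prove the claim, take a point of $Z^\chi$. By equivariance, all flags in its gallery are graded by colour. Each of them induces a flag for $G^\chi$. The position $w$ is equivalent to the pair consisting of the colour pattern $\chi w$ and the position of the induced flag.

A step between two different colours is not a stay, by condition (1) above, and it leaves the induced flag unchanged. A step between two equal colours moves the induced flag by a simple reflection. It is a stay for $G^\chi$ if and only if it is a stay for $G$.

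Adapted flags induce adapted flags. Minimal galleries induce minimal galleries: two graded flags have a common graded basis, and a minimal gallery between them swaps each pair of basis vectors at most once. Hence the induced gallery is the one in Construction \ref{con:strata} for $\tilde Q$, up to the order of steps at different vertices. All its discrete data are determined by $\chi$ and by those of $Z$. This proves the claim.
\end{proof}

\section{Topological mirror symmetry for multiplicative quiver varieties}

\subsection{Weights and the parameter}
Suppose that $q$ is central. Let $\varpi$ be the proper map from $X_B$ to the quotient of the simple locus of $R$ by $\bar G$, and put $v=\dim G/B$. The preimage of $X_G$ is a $G/B$-bundle of codimension $v$ in $X_B$. Its normal bundle is its relative cotangent bundle. Pullback, Gysin and trace maps give
\[
\Lambda_{X_G}(-v)[-2v]\longrightarrow R\varpi_*\Lambda\longrightarrow\Lambda_{X_G}(-v)[-2v].
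\]
The composite is multiplication by $\pm\prod d_i!$. So if $\Lambda$ is a field,
\begin{equation}\label{eq:springer}
L|_{X_G}(-v)[-2v]\ \text{ is a direct summand of }\ R\varpi_*L.
\end{equation}

\begin{lemma}\label{lem:weights}
The groups $H^i_c(X,L_\lambda)$ are of Hodge--Tate type. The dimensions of their weight-graded pieces are locally constant in the generic parameter $q$. If $X=X_B$, so are the cohomology groups with coefficients in $\Z_\ell[\zeta_n]$. If $q$ is defined over a $p$-adic field, then $\dim\Gr^W_{2j}H^i_c$ is the multiplicity of $\Lambda(-j)$ in $H^i_c$, for a small enough open subgroup of the Galois group and $\Lambda$ a field.
\end{lemma}
\begin{proof}
Let $X=X_B$. Up to a shift and a Tate twist, the cohomology of a stratum is that of a Kummer sheaf on a torus. In each degree it is a sum of copies of a single Tate object, both as a Hodge structure and for an open subgroup of the Galois group. The first and last claims follow from the long exact sequences of the filtration, which are strict for the weight filtration.

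Now let $q$ vary. By \eqref{eq:product}, the direct images with compact support of each stratum are lisse on the generic locus of $T^1$. So the same holds for the whole family. These direct images therefore underlie variations of mixed Hodge structure \cite{Sa}, which proves local constancy.

The case of $X_G$ follows from \eqref{eq:springer}, which also holds in families.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\lambda_e=\zeta_n^{m_e}$, so that $L_\lambda=f^*\Ku$ and $X^\lambda=X^{\mu_n}$. By Lemmas \ref{lem:fixed} and \ref{lem:weights}, we may move $q$ within its connected component of the generic locus. We choose it to have finite order prime to $n$, as follows.

For $X_B$ the generic locus is connected. Take integers $\vartheta_i$, one for each basis vector, with sum zero and no vanishing non-empty proper subsum. Put $q=\zeta_M^\vartheta$ for a large prime $M$.

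For $X_G$ put $g=\gcd(d)$. A component is determined by the primitive $g$-th root of unity $\prod q_i^{d_i/g}$. This value is attained by some $q_0\in\mu_g^{Q_0}$. Choose $\vartheta\in\Z^{Q_0}$ orthogonal to $d$, but to no dimension vector $d'<d$ that is not proportional to $d$. Put $q=q_0\zeta_M^\vartheta$ for a large prime $M$.

In both cases $q$ remains generic modulo every prime dividing $n$. Fix such a prime $p$, write $n=p^kn'$, and let $F=X^{\mu_{p^k}}$. We claim that there is a Galois-equivariant isomorphism
\begin{equation}\label{eq:step}
R\Gamma_c(X_{\bar\eta},L)\simeq\bigoplus_rR\Gamma_c(F^r_{\bar\eta},L)(-r)[-2r],
\end{equation}
where $\Lambda$ is a field if $X=X_G$. For $X_B$ this follows from Theorem \ref{thm:abstract} and Propositions \ref{prop:system} and \ref{prop:paved}.

Let $X=X_G$. By \eqref{eq:springer}, the map $c_X$ is a direct summand of $c_{X_B}$, up to shift and twist. So it is an isomorphism. The same argument for the covering quiver shows that $c_F$ is an isomorphism. By Theorem \ref{thm:phase}, it remains to identify $\mathcal H$ with $L(-r)$.

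By \eqref{eq:springer}, the sheaf $\mathcal H(-v)$ is a summand of the cohomology sheaf of $R\varpi_*R\Psi L$ in degree $2r+2v$. We know $R\Psi L$ on $X_B$ from Theorem \ref{thm:abstract}. Over a piece $Y^\chi/\overline{G^\chi}$ of $F$, the fixed locus of $X_B$ is a bundle with connected structure group. Its fibre $(G/B)^\chi$ is a union of flag varieties. So the cohomology sheaf in question restricts on this piece to a sum of copies of $L(-r-v)$. Hence $\mathcal H\simeq L(-r)$, and \eqref{eq:step} follows.

By Lemma \ref{lem:weights}, the isomorphism \eqref{eq:step} gives the expected equality of dimensions in each weight. By Lemma \ref{lem:fixed}, $F$ is a union of varieties of the same kind for $\tilde Q$, and $\gcd(\tilde d)$ divides $\gcd(d)$. On these varieties $L$ becomes $\tilde f^*\Ku^{p^k}$, where $\Ku^{p^k}$ has order $n'$. The fixed locus of $\mu_{n'}$ for the action through $\tilde m$ is $X^{\mu_n}$. Both parts of the theorem now follow by induction on the number of primes dividing $n$.
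\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
The stringy cohomology of $[X[\Gamma]/\Gamma']$ is the sum, over $\gamma\in\Gamma'$, of the $\Gamma'$-invariant cohomology of $X[\Gamma]^\gamma$. On each component the Hodge type is shifted by $(a,a)$ and the degree by $2a$, where $a$ is the fermionic shift.

Up to trivial summands, the tangent space of $X$ at a fixed point has class $[TR]-[\mathfrak p]-[\mathfrak p^*]$. This class is self-dual, so $a$ is half the codimension. The group $\Gamma'$ acts trivially on the cohomology of $X[\Gamma]^\gamma$, because its action extends to a connected torus. So the sector of $\gamma$ contributes
\[
\bigoplus_{\lambda\in\Gamma}H^*_c(X^\gamma,L_\lambda).
\]
By Lemma \ref{lem:fixed}, $X^\gamma$ is a union of varieties for a covering quiver. Both the action of $\lambda$ on it and the local system $L_\lambda$ come from the pullback of $\lambda$ to that quiver. Hence Theorem \ref{thm:main}(a) applies.

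The stringy mixed Hodge numbers of $[X[\Gamma]/\Gamma']$ are therefore those of
\[
\bigoplus_{(\lambda,\gamma)\in\Gamma\times\Gamma'}\ \bigoplus_{F\subset X^\lambda\cap X^\gamma}H_c^{*-2r_F}(F,\C)(-r_F),\qquad 2r_F=\codim_XF,
\]
where $F$ runs over connected components. This expression is symmetric in $\Gamma$ and $\Gamma'$.
\end{proof}

\end{document}
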